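\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\title{Selmer varieties for metabelian fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be the maximal metabelian quotient of the $\Q_p$-pro-unipotent fundamental group of a smooth projective curve of genus $g\geq 2$ over a number field. We prove that the second Galois cohomology of its $n$-th graded piece has dimension $O(n^{2g-2})$, for every curve and every prime $p$. Coates and Kim obtained this on average over $n$, for CM Jacobians and split primes. Over $\Q$, it follows that the metabelian Selmer variety has asymptotically half the dimension of the local one, and cuts out a finite set of points. For twisted Fermat curves and for curves with geometrically simple CM Jacobian, we save a further factor $n^{1-\epsilon}$ on average along an arithmetic progression of degrees.
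\end{abstract}

Let $X$ be a smooth, proper, geometrically connected curve of genus $g\geq 2$ over a number field $K$, with Jacobian $J$ and a base-point $b\in X(K)$. Fix a prime $p$ and a finite set $T$ of places of $K$ containing the infinite places, the places above $p$, and the places of bad reduction. Write $G_T$ for the Galois group of the maximal extension of $K$ unramified outside $T$. It acts on the $\Q_p$-pro-unipotent \'etale fundamental group $U$ of $(X_{\bar K},b)$, and on the metabelian quotient
$$W=U/[U^2,U^2].$$
Superscripts refer to the descending central series, and we put
$$W_n=W/W^{n+1},\qquad Z_n=W^n/W^{n+1}.$$
Thus $Z_1$ is the Tate module $V=T_pJ\otimes\Q_p$, and $\dim Z_n$ grows like $n^{2g-1}$.

When $K=\Q$ and $p$ is an odd prime of good reduction, the torsors that are crystalline at $p$ form Kim's Selmer variety $H^1_f(G_T,W_n)$ (\cite{kim1}, \cite{kim2}, \cite{CK}). There is a commutative diagram
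$$\begin{array}{ccc}
X(\Q)&\longrightarrow&X(\Q_p)\\
\downarrow&&\downarrow\\
H^1_f(G_T,W_n)&\longrightarrow&W_n^{DR}/F^0.
\end{array}$$
Let $X(\Q_p)_{W,n}\supset X(\Q)$ be the set of local points that map into the Zariski closure of the image of the lower arrow. This set is finite as soon as the Selmer variety has smaller dimension than $W_n^{DR}/F^0$. By the Euler characteristic formula, the difficulty in comparing these dimensions lies in the groups $H^2(G_T,Z_n)$.

Coates and Kim \cite{CK} proved that
\begin{equation}\label{ck}
\sum_{i\leq n}\dim H^2(G_T,Z_i)=O(n^{2g-1})
\end{equation}
when $K=\Q$, the Jacobian is geometrically isogenous to a product of CM abelian varieties, and $p$ splits in the CM fields. Ellenberg and Hast \cite{EH} extended the Diophantine conclusion to curves that geometrically dominate such a curve. For further work on the CM case, see \cite{dogra} and \cite{martin}.

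Recently Zehavi \cite{zehavi} proved the dimension inequality for the full quotients $U/U^{n+1}$, for all curves over $\Q$ and all large $n$. (He also reports an argument proposed by Yap for infinitely many $n$.) His main theorem bounds $H^2$, with coefficients in an irreducible representation of $GSp_{2g}$ of highest weight $\lambda$ and dimension $d_\lambda$, by a constant times
$$\min\{d_\lambda,\ (1+\|\lambda\|)^{2g^2-1}/d_\lambda\}.$$
For $Z_n$ we have $\lambda=(n-1,1,0,\ldots,0)$, and this is the trivial bound $O(n^{2g-1})$. It therefore leaves the metabelian problem open. We remove the hypotheses from (\ref{ck}), and prove the bound in each degree separately.

\begin{thm}\label{main}
For every $X/K$ and every prime $p$, there is a constant $B$, depending on $X$, $p$ and $T$, such that
$$\dim H^2(G_T,Z_n)\leq Bn^{2g-2}$$
for all $n\geq 1$.
\end{thm}

This determines the size of the Selmer variety.

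\begin{cor}\label{dims}
Let $K=\Q$, and let $p$ be an odd prime of good reduction. Then
\begin{align*}
\dim H^1_f(G_T,W_n)&=\frac{g-1}{(2g)!}\,n^{2g}+O(n^{2g-1}),\\
\dim W_n^{DR}/F^0&=\frac{2g-2}{(2g)!}\,n^{2g}+O(n^{2g-1}).
\end{align*}
\end{cor}

\begin{cor}\label{finite}
Under the same assumptions, $X(\Q_p)_{W,n}$ is finite for all large $n$.
\end{cor}

The locus attached to $U/U^{n+1}$ lies inside $X(\Q_p)_{W,n}$, so this strengthens the finiteness statement of \cite{zehavi}. Among infinite-dimensional quotients of $U$ defined by Lie identities, $W$ is the smallest (see the remark following the proof).

It is natural to ask whether the exponent can be lowered. The conjectures of Jannsen \cite{jannsen} and Bloch--Kato predict that $H^2(G_T,Z_n)$ injects into the local cohomology groups for $n\geq3$, and hence vanishes in the CM case. We do not prove this. We can, however, improve on (\ref{ck}) in a positive proportion of degrees under the following hypothesis. Here $\kappa$ is the cyclotomic character, $c$ is complex conjugation, and $\chi^c(\sigma)=\chi(c\sigma c)$.
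\begin{quote}
(CM) \ $K=\Q$, $p$ is odd, and there is a CM field $F$, unramified at $p$, over which $V$ is a direct sum of characters $\chi_i:G_F\to\Z_p^*$ satisfying $\chi_i\chi_i^c=\kappa$.
\end{quote}

\begin{thm}\label{cm}
Assume (CM). There is an integer $e\geq1$ such that, for every $\epsilon>0$,
$$\sum_{\substack{i\leq n\\ i\equiv2\ (\mathrm{mod}\ e)}}\dim H^2(G_T,Z_i)=O(n^{2g-2+\epsilon}).$$
\end{thm}

The hypothesis covers the explicit examples of \cite{CK}. It holds for the twisted Fermat curves
$$a_1x^m+a_2y^m=a_3z^m,\qquad m\geq4,$$
when $p\equiv1\pmod m$. It also holds when $J$ is geometrically simple with CM by a field in which the odd prime $p$ splits completely.

As in \cite{CK} and \cite{zehavi}, theorem \ref{main} is reduced to bounding the kernel of a non-zero element of an Iwasawa algebra, acting here on $\Sym^nV$. We measure the kernel by reducing an order in the endomorphism algebra modulo $p$, a device due to Fu \cite{fu} and used by Zehavi. Their arguments rest on faithfulness theorems for central reductions of enveloping algebras (see \cite{AW}). Symmetric powers see only a much smaller quotient, a ring of differential operators on projective space. The new point is that the Iwasawa algebra is still faithful there, which we prove by an elementary substitution in power series.

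For theorem \ref{cm}, we show that the integral zeros of an Iwasawa power series are sparse outside finitely many hyperplanes. Thorne's theorem on adjoint Selmer groups \cite{thorne} then shows that the hyperplanes which occur miss a whole residue class of weights.

\section{Preliminaries on Iwasawa algebras}

Fix $d\geq2$ and put $\cG=1+p^2M_d(\Z_p)$. For a closed subgroup $\Gamma\subset\cG$, we regard $\Z_p[[\Gamma]]\subset\Z_p[[\cG]]$ as a ring of $\Z_p$-valued measures. It is left and right Noetherian and has no zero-divisors \cite{lazard}. In particular, a finitely generated module is torsion if and only if it has no non-zero homomorphism to $\Z_p[[\Gamma]]$. Write
$$S_n=\Sym^n(\Q_p^d),\qquad s_n=\dim S_n=\binom{n+d-1}{d-1}.$$
We begin with Kronecker's substitution.

\begin{lem}\label{kron}
If $h\in\F_p[[y_0,\ldots,y_m]]$ is non-zero, then $h(s,s^q,\ldots,s^{q^m})\neq0$ for all large integers $q$.
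\end{lem}
{\em Proof.} Order exponents lexicographically, with the last coordinate most significant. Let $\alpha$ be the least exponent occurring in $h$, and take $q>|\alpha|=\sum\alpha_i$. If $\beta$ is another exponent occurring in $h$, and $k$ is the last index at which the two differ, then
$$\sum_i(\beta_i-\alpha_i)q^i\geq q^k-\sum_{i<k}\alpha_iq^i>0.$$
So the term coming from $\alpha$ is not cancelled. $\Box$

\begin{lem}\label{faithful}
A non-zero element $f\in\Z_p[[\cG]]$ acts non-trivially on some $S_n$.
\end{lem}
{\em Proof.} Suppose that $f$ kills every $S_n$. We may assume that $p\nmid f$. Writing $\gamma=1+p^2A$, we transport $f$ to a measure $\mu$ on the {\em additive} group $M_d(\Z_p)$. Its transform
$$\hat\mu=\int\prod_{i,j}(1+y_{ij})^{A_{ij}}\,d\mu\in\Z_p[[y_{ij}]]$$
is non-zero modulo $p$.

For $v\in\Z_p^d$ and all $n\geq 0$, we have $\int(\gamma v)^n\,df=f\cdot v^n=0$. Thus every polynomial in the coordinates of $\gamma v=v+p^2Av$ has integral zero. Polynomials are dense in the continuous functions, so the push-forward of $\mu$ under $A\mapsto Av$ is zero. The same then holds for $A\mapsto u^tAv$, for any $u\in\Z_p^d$. In other words, $\hat\mu$ is killed by the substitution
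$$1+y_{ij}\mapsto(1+s)^{u_iv_j}.$$
Take $u_i=q^{d(i-1)}$ and $v_j=q^{j-1}$, with $q$ a large power of $p$. Modulo $p$, the $d^2$ variables are sent to $s,s^q,\ldots,s^{q^{d^2-1}}$. This contradicts lemma \ref{kron}. $\Box$

\begin{prop}\label{kernel}
If $f\in\Z_p[[\cG]]$ is non-zero, then $\dim S_n/fS_n=O(n^{d-2})$.
\end{prop}
{\em Proof.} Identify $\oplus_nS_n$ with $\Q_p[x_1,\ldots,x_d]$. Let $\cD$ be the $\Z_p$-algebra of differential operators with basis $x^\alpha\partial^\beta$, $|\alpha|=|\beta|$, filtered by the order $|\beta|$. The Euler operator $E=\sum x_i\partial_i$ is central in $\cD$ and acts on $S_n$ as $n$. The associated graded ring of $\cD$ is the part of $\Z_p[x,\xi]$ having equal degrees in $x$ and $\xi$, and the symbol of $E$ is $\rho=\sum x_i\xi_i$.

Let $\cB$ be the set of basis elements with $\alpha_d\beta_d=0$. Division by $\rho$, with leading term $x_d\xi_d$, shows that their symbols form a basis of the graded ring over $\Z_p[\rho]$. So $\cB$ is a basis of $\cD$ over $\Z_p[E]$, compatible with the filtration. Consequently, the ring
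$$\bar\cD_n=\cD/(p,E-n)$$
has $\F_p$-basis $\cB$, and its graded ring is a subring of $\F_p[x,\xi]/(\rho)$. Since $d\geq2$, the polynomial $\rho$ is irreducible. Hence $\bar\cD_n$ has no zero-divisors.

The set $\cB$ has $s_k^2-s_{k-1}^2$ elements of order $k$, and so $s_k^2$ elements of order at most $k$. Let $R_n$ be the image of $\cD$ in $\End(S_n)$. It has rank $s_n^2$, because the $x^\alpha\partial^\beta$ of order $n$ act as non-zero multiples of the matrix units. Elements of $\cB$ of order greater than $n$ act as zero. So those of order at most $n$ give a $\Z_p$-basis of $R_n$. Therefore
\begin{equation}\label{iso}
\text{the map $\bar\cD_n\to R_n/p$ is injective on elements of order $\leq n$.}
\end{equation}

An element of $\cG$ acts on polynomials by a substitution $x_j\mapsto x_j+p^2l_j$, with integral linear forms $l_j$. By Taylor's formula, this is the operator
$$\sum_\beta\frac{p^{2|\beta|}}{\beta!}\,l^\beta\partial^\beta,$$
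whose terms of order $k$ lie in $p^k\cD$. Integrating, we find that $f$ acts on all the $S_n$ through one element of the $p$-adic completion of $\cD$. We write it as
$$\sum_{P\in\cB}c_P(E)P,\qquad c_P\in\Z_p\langle E\rangle,\quad c_P\to0.$$
By lemma \ref{faithful}, the $c_P$ are not all zero. The Tate algebra $\Q_p\langle E\rangle$ is a principal ideal domain with multiplicative Gauss norm. So $c_P=hc_P'$, where $h\neq0$, the $c'_P$ tend to zero, and finitely many of them generate the unit ideal. The last property gives a $\delta>0$ such that $\max_P|c'_P(n)|\geq\delta$ for all $n\in\Z_p$. Choose $m$ such that $\|c'_P\|<\delta$ whenever $P$ has order greater than $m$.

Let $n\geq m$ and $h(n)\neq0$; this excludes finitely many $n$. Divide $\sum c'_P(n)P$ by a coefficient of largest absolute value. We obtain an operator $\theta$ that acts on $S_n$ as a non-zero multiple of $f$, and whose reduction $\bar\theta\in\bar\cD_n$ is non-zero of order at most $m$. Right multiplication by $\bar\theta$ maps the elements of order $\leq n-m$ injectively to elements of order $\leq n$. By (\ref{iso}), right multiplication by $\theta$ has rank at least $s_{n-m}^2$ on $R_n/p$, and hence on $\End(S_n)$. Its rank on $\End(S_n)$ equals $s_n\dim fS_n$. We conclude that
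$$\dim S_n/fS_n\leq\frac{s_n^2-s_{n-m}^2}{s_n}\leq2(s_n-s_{n-m})=O(n^{d-2}).\quad\Box$$

We now pass to Galois cohomology. This reduction follows \cite{CK} and \cite{zehavi}, and the standard facts it uses are in \cite{NSW}, chapter VIII.

\begin{prop}\label{galois}
Let $V$ and $V'$ be any finite-dimensional continuous $\Q_p$-representations of $G_T$, with $d=\dim V\geq2$. Suppose that the kernel of the action on $V$ acts trivially on $V'$ and on $\Q_p(1)$. Then
$$\dim H^2(G_T,V'\otimes\Sym^nV)=O(n^{d-2}).$$
\end{prop}
{\em Proof.} Restriction to an open subgroup is injective on cohomology with coefficients in a $\Q_p$-vector space. After choosing a basis of a stable lattice in $V$, we may therefore assume that $K$ is totally imaginary and that the image $\Gamma$ of $G_T$ lies in $\cG$. Write $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=\Z_p[[\Gamma]]$.

The group $G_T$ has $p$-cohomological dimension at most two, and its cohomology with finite $p$-primary coefficients is finite. So $N\mapsto H^2(G_T,N(1))$ is a right exact functor on finitely generated left $\Lambda$-modules, and
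\begin{equation}\label{control}
H^2(G_T,N(1))=M\otimes_\Lambda N,\qquad M=H^2(G_T,\Lambda(1)).
\end{equation}
Taking $N=\F_p$ and using Nakayama's lemma, we see that the compact right module $M$ is finitely generated.

We claim that $M$ is torsion. By Shapiro's lemma, it is the inverse limit of the groups $H^2(G_{L,T},\Z_p(1))$ over the finite Galois subextensions $L$ of $K_\infty/K$. Class field theory gives exact sequences
$$0\to Cl_T(L)\otimes\Z_p\to H^2(G_{L,T},\Z_p(1))\to\oplus_w\Z_p,$$
where $Cl_T(L)$ is the $T$-class group and $w$ runs over the finite places above $T$. By (\ref{control}), a homomorphism $\phi:M\to\Lambda$ induces maps from the middle terms to $\Z_p[\Gal(L/K)]$. These kill the class groups, which are finite. So $\phi$ factors through a submodule of $\oplus_v\Z_p[[\Gamma_v\backslash\Gamma]]$, where $v$ runs over the finite places in $T$ and $\Gamma_v$ is a decomposition group. Since $K_\infty\supset\mu_{p^\infty}$, no $\Gamma_v$ is trivial, and this last module is torsion. Hence $\phi=0$, proving the claim.

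Let $N_0$ be a stable lattice in $V'(-1)$, and put $M'=M\otimes_{\Z_p}N_0$ with the action $(x\otimes y)\gamma=x\gamma\otimes\gamma^{-1}y$. This is again finitely generated and torsion. Indeed, $M$ is a quotient of a finite sum of modules $\Lambda/f\Lambda$ with $f\neq0$, and $(\Lambda/f\Lambda)\otimes N_0$ is the cokernel of an injective endomorphism of the free module $\Lambda\otimes N_0$. So $M'$ is a quotient of a finite sum $\oplus_j\Lambda/f_j\Lambda$ with all $f_j\neq0$. By (\ref{control}),
$$H^2(G_T,V'\otimes S_n)=M'\otimes_\Lambda S_n$$
is a quotient of $\oplus_jS_n/f_jS_n$. Now apply proposition \ref{kernel}. $\Box$

\section{Preliminaries on zeros of power series}

This section and the next are needed only for theorem \ref{cm}, and in both we take $p$ odd. We write $\|\alpha\|=\max|\alpha_i|$ for the archimedean size of an integer vector. For a non-zero $\phi\in\C_p\langle x_1,\ldots,x_k\rangle$, let $\deg\phi$ be the degree of the polynomial obtained by scaling $\phi$ to Gauss norm one and reducing modulo the maximal ideal.

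\begin{lem}\label{grid}
The series $\phi$ has at most $k\deg(\phi)(2n+1)^{k-1}$ zeros $\alpha\in\Z^k$ with $\|\alpha\|\leq n$. Moreover, $\deg$ is bounded on the $\C_p$-span of any finite subset of $\Q_p\langle x_1,\ldots,x_k\rangle$.
\end{lem}
{\em Proof.} Put $N=2n+1$. We may assume that $\phi$ has norm one and that $N>\deg\phi$. The image of $\mathcal O_{\C_p}\langle x\rangle$ in the ring of functions on the grid is free on the monomials with all exponents less than $N$. Modulo the maximal ideal, multiplication by $\phi$ is injective on the span of the monomials with all exponents less than $N-\deg\phi$. So $\phi$ is non-zero at $(N-\deg\phi)^k$ or more points of the grid, which gives the first assertion.

For the second, choose a $\Z_p$-basis for the intersection of the $\Q_p$-span with $\Z_p\langle x\rangle$. The reductions of its members are linearly independent, so the reduction of any element of norm one in the $\C_p$-span is a linear combination of them. $\Box$
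\medskip

The next lemma is an instance of the determinant method of Bombieri and Pila \cite{BP}. Much more general $p$-adic versions are proved in \cite{CCL}.

\begin{lem}\label{det}
Let $\phi\in\Z_p\langle x_1,\ldots,x_d\rangle$ be non-zero and let $\epsilon>0$. There is an integer $D$ such that the zeros $\alpha\in\Z^d$ of $\phi$ with $\|\alpha\|\leq n$ lie on $O(n^\epsilon)$ hypersurfaces of degree at most $D$.
\end{lem}
{\em Proof.} By compactness, the order of vanishing of $\phi$ at points of $\Z_p^d$ is bounded by some $k\geq1$. For $L>k$, put $P_L=\Z_p[y_1,\ldots,y_d]/(y_1,\ldots,y_d)^L$ and
$$h=\rank P_L-\rank P_{L-k}\leq kL^{d-1}.$$
For each $a\in\Z_p^d$, multiplication by $\phi(a+y)$ on $P_L$ has a non-zero minor of size $\rank P_{L-k}$. By compactness again, it has one of valuation at most $C$, where $C$ is independent of $a$. Hence $p^C\cdot(P_L/\phi(a+y))$ is generated by $h$ elements.

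Choose $D$ minimal with $R:=\binom{D+d}{d}\geq2h$. Then $D/L\to0$ as $L\to\infty$, and we fix $L$ with $2dD/L<\epsilon$. Take $R$ integral zeros $\alpha^{(i)}$ of size at most $n$ in a ball $a+p^m\Z_p^d$. Let $\Delta$ be the determinant of the values at these points of the monomials of degree at most $D$. Evaluation at $y=\alpha^{(i)}-a$ defines a homomorphism
$$P_L/\phi(a+y)\to(\Z/p^{mL})^R$$
whose image contains the columns of this matrix. After multiplication by $p^C$, the columns therefore lie, modulo $p^{mL}$, in the span of $h$ vectors. So $p^{mL(R-h)}$ divides $p^{CR}\Delta$.

On the other hand, $\Delta$ is an integer of size at most $(Rn^D)^R$. It must vanish if $p^{mL/2}>p^CRn^D$, and this can be arranged with $p^m=O(n^{2D/L})$. The zeros in each ball then lie on one hypersurface of degree at most $D$, and there are $p^{md}=O(n^\epsilon)$ balls. $\Box$
\medskip

Let $\bD$ be the open polydisc $\{t:|t_i-1|<1\}$ of dimension $d\geq2$, viewed as a Berkovich analytic group over $\C_p$. The elements of
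$$\cA=\Z_p[[t_1-1,\ldots,t_d-1]]$$
are bounded functions on $\bD$. They include $t^m=\prod t_i^{m_i}$ for $m\in\Z_p^d$. The map $\Log=p^{-1}\log:\bD\to\A^d$ is an \'etale Galois covering with group $\mu=(\mu_{p^\infty})^d$, in the sense of \cite{dejong}. The following lemma is of Ax--Lindemann type. For related rigidity results concerning torsion points, see \cite{monsky} and \cite{serban}.

\begin{lem}\label{AL}
Let $Y\subset\A^d$ be an irreducible algebraic hypersurface over $\C_p$, with smooth locus $Y^\circ$. If a non-zero $f\in\cA$ vanishes on a non-empty open subset of $\Log^{-1}(Y^\circ)$, then $Y$ is a hyperplane.
\end{lem}
{\em Proof.} The space $\Log^{-1}(Y^\circ)$ is smooth, so $f$ vanishes on one of its connected components $C$. Let $\mu'\subset\mu$ be the stabilizer of $C$. Since the analytic space $Y^\circ$ is connected, $C\to Y^\circ$ is a Galois covering with group $\mu'$.

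Suppose that $\mu'=\mu$, and choose $t_0\in C(\C_p)$. The series $f(t_0t)$ is the transform of a bounded measure on $\Z_p^d$, and it vanishes on $\mu$. The measure then kills all locally constant functions, so $f=0$, a contradiction.

Thus $\mu'\neq\mu$, and there is a non-zero $m\in\Z_p^d$ with $\zeta^m=1$ for all $\zeta\in\mu'$. The function $t^m$ on $C$ descends to a bounded analytic function on $Y^\circ$. Such a function is constant: any two $\C_p$-points of $Y^\circ$ lie on an irreducible algebraic curve, and a bounded function on the normalization of that curve extends to its smooth completion. Taking logarithms, we find that $\langle m,x\rangle$ is constant on $Y$. $\Box$
\medskip

Let $I\subset\cA$ be an ideal. A hyperplane $\langle m,x\rangle=k$, with $m\in\Z^d$ primitive and $k\in\Z$, will be called {\em special} for $I$ if $I$ vanishes on the whole of $\{t\in\bD:t^m=\exp(pk)\}$.

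\begin{prop}\label{zeros}
If $I\neq0$, there is a finite set of special hyperplanes with the following property. For every $\epsilon>0$, the number of $\alpha\in\Z^d$ outside these hyperplanes such that $\|\alpha\|\leq n$ and $I$ vanishes at $\exp(p\alpha)$ is $O(n^{d-2+\epsilon})$.
\end{prop}
{\em Proof.} Take a non-zero element of $I$ and divide out the powers of $p$ to obtain $f$. By lemma \ref{kron}, $f$ is non-zero modulo $p$ along the one-parameter subgroup with exponents $(1,q,\ldots,q^{d-1})$, for $q$ a large power of $p$. The proposition is unaffected by changes of coordinates in $GL_d(\Z)$. By Weierstrass preparation, we may thus assume that $f$ is a distinguished polynomial in $t_d-1$, of degree $l\geq1$. (If $f$ is a unit, there is nothing to prove.)

Write $x'=(x_1,\ldots,x_{d-1})$. Let $\cZ$ be the part of the zero locus of $f$ on which $(t_1,\ldots,t_{d-1})=\exp(px')$ with all $|x_i|\leq1$. It is an affinoid of pure dimension $d-1$, defined by an algebra that is free of rank $l$ over $\Q_p\langle x'\rangle$. On it we have $|t_d-1|\leq|p|^{1/l}$, so the coordinates of $\Log$ belong to this algebra.

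Consider an irreducible component of $\cZ$ over $\C_p$. Since $\Log$ is \'etale, the Zariski closure of its image is either $\A^d$ or an irreducible hypersurface $Y$. In the second case, the component contains a non-empty open subset of $\Log^{-1}(Y^\circ)$, so $Y$ is a hyperplane by lemma \ref{AL}. Let $Y_1,\ldots,Y_r$ be the hyperplanes that arise in this way.

Apply lemma \ref{det} to $\phi(x)=f(\exp(px))$, and decompose the resulting hypersurfaces over $\C_p$. The zeros outside the $Y_j$ then lie on $O(n^\epsilon)$ irreducible hypersurfaces $Q=0$ of degree at most $D$, all different from the $Y_j$. For such a $Q$, the function $Q\circ\Log$ vanishes on no component of $\cZ$. Its norm $N_Q\in\C_p\langle x'\rangle$ is therefore non-zero. The norm is a form of degree $l$ in the coefficients of $Q$, so all the $N_Q$ lie in the $\C_p$-span of a fixed finite subset of $\Q_p\langle x'\rangle$. By lemma \ref{grid}, $N_Q$ has $O(n^{d-2})$ integral zeros of size at most $n$, uniformly in $Q$. Every common integral zero of $\phi$ and $Q$ projects to a zero of $N_Q$, with at most $l$ in each fiber. So there are $O(n^{d-2+\epsilon})$ zeros outside the $Y_j$.

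It remains to discard those $Y_j$ that are not special. If the integer points of $Y_j$ do not span it affinely, only $O(n^{d-2})$ of them have size at most $n$. Otherwise, we can change coordinates so that $Y_j$ is $x_d=k$, with $k\in\Z$. If it is not special, some element of $I$ stays non-zero on setting $t_d=\exp(pk)$. Lemma \ref{grid} then bounds the contribution of $Y_j$ by $O(n^{d-2})$. $\Box$

\section{Preliminaries on complex multiplication}

Let us first verify (CM) for the two classes of examples. For a twisted Fermat curve, take $F=\Q(\mu_m)$. Then $V$ is a sum of lines on which the group $\mu_m^2$ of automorphisms acts by distinct characters. Complex conjugation takes each line to the line with the inverse character, and these two lines are dual under the Weil pairing. So $\chi_i\chi_i^c=\kappa$.

If $J$ is geometrically simple with CM by $K_0$, its endomorphisms are defined over the reflex field $F$ (\cite{shimura}, 8.5). This is a CM field inside the Galois closure of $K_0$, so it is unramified at $p$. The automorphism of $K_0$ induced by $c$ takes the CM type to its conjugate. As the type is primitive, this automorphism is complex conjugation, that is, the Rosati involution. The same argument now applies to the eigenlines of $K_0$.

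We will use the following theorem of Thorne (\cite{thorne}, main theorem), which extends earlier work of Newton and Thorne \cite{NT}. Let $F'$ be a CM field with maximal real subfield $F^+$. Let $\pi$ be a regular algebraic cuspidal representation of $GL_2(\A_{F'})$, with $p$-adic Galois representation $r$. Suppose we are given a {\em polarization}, that is, a Hecke character $\nu$ of $F^+$ such that $\pi^c\simeq\pi^\vee\otimes(\nu\circ N_{F'/F^+})$ and $\nu_u(-1)=1$ for all $u|\infty$. This determines a pairing between $r$ and $r^c$. It also extends $\ad r$ to $G_{F^+}$, with $c$ acting as minus the adjoint for that pairing. The theorem states that
$$H^1_f(F^+,\ad r)=0$$
provided that $r$ remains irreducible over $F'(\mu_{p^\infty})$.

\begin{lem}\label{anti}
Let $F$ be a CM field unramified at $p$, and let $\eta$ be the $p$-adic character of $G_F$ attached to an algebraic Hecke character. If $\eta\eta^c=1$ and no Hodge--Tate weight of $\eta$ is zero, then $H^1_f(F,\eta)=0$.
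\end{lem}
{\em Proof.} Let $F^+$ be the maximal real subfield. The transfer of $\eta$ to $G_{F^+}$ is trivial on $G_F$, and also on $c$, since $c^2=1$. So the Hecke character $\eta$ is trivial on $\A_{F^+}^*$. Its infinite components are $(z/\bar z)^{k_u}$, with all $k_u\neq0$.

A CM field has unitary Hecke characters with infinite components $(z/|z|)^{j_u}$ for arbitrary integers $j_u$. Also, a character of finite order that is trivial on $\A_{F^+}^*$ has the form $\lambda_1/\lambda_1^c$ with $\lambda_1$ of finite order, by Tate's theorem on lifting projective representations. Hence $\eta=\lambda/\lambda^c$ for a Hecke character $\lambda$ with infinite components $(z/|z|)^{k_u}$.

Choose an imaginary quadratic field $K_1\not\subset F$ unramified at $p$, and put $F'=F^+K_1$ and $F''=FK_1$. Let $\lambda'$ be a unitary Hecke character of $F'$ with infinite components $(z/|z|)^{k_u+1}$. Induce $\lambda$ to $GL_2(\A_{F^+})$, base change to $F'$, and twist by $\lambda'$. The result $\pi$ is cuspidal, since $\eta$ has infinite order. Its parameter at $u$ is
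$$(z/\bar z)^{1/2}\oplus(z/\bar z)^{k_u+1/2},$$
so $\pi$ is regular algebraic. Write $\delta$ for the character of a quadratic extension. Then $\pi$ has the polarization
$$\nu=\delta_{F/F^+}\cdot\lambda|_{\A_{F^+}^*}\cdot\lambda'|_{\A_{F^+}^*}.$$
Since $\pi\simeq\pi\otimes\delta_{F''/F'}$, the character $\nu\delta_{F/F^+}\delta_{F'/F^+}$ is a second polarization.

The representation $r$ is induced from $F''$, where it is a sum of two characters with ratio $\eta$. We have $F''\not\subset F'(\mu_{p^\infty})$, because $F''$ is unramified at $p$. Also, $\eta$ is non-trivial over $F''(\mu_{p^\infty})$, since otherwise we would have $\eta^2=\eta\eta^c=1$ over $F''$. So Thorne's theorem applies to both polarizations.

The off-diagonal matrices in $\ad r$ form the summand $R=\Ind_{G_{F''}}^{G_{F'}}\eta$. The two pairings differ by $\mathrm{diag}(1,-1)$, so the two actions of $c$ on $R$ differ by a sign. The sum of these two extensions of $R$ is its induction to $G_{F^+}$. Shapiro's lemma now gives $H^1_f(F'',\eta)=H^1_f(F',R)=0$, and $H^1_f(F,\eta)$ injects into this group. $\Box$
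\medskip

Now assume (CM), and put $d=2g$. Inertia groups away from $p$ act on $V$ through finite quotients. By weak approximation and Krasner's lemma, there is a totally real field, unramified at $p$, over which they act trivially. Replacing $F$ by its compositum with this field, we may assume that the $\chi_i$ are unramified outside the set $\Sigma$ of places above $p$ and $\infty$. By the Weil pairing, we may number them so that $\chi_1\chi_2=\kappa$.

For $\alpha\in\Z^d$, put $\chi^\alpha=\prod\chi_i^{\alpha_i}$ and $w(\alpha)=\sum\alpha_i$. For $v|p$, let $h_v(\alpha)$ be the Hodge--Tate weight of $\chi^\alpha$ at $v$. One of $\chi_1,\chi_2$ has weight $0$ at $v$ and the other has weight $1$. So the linear forms $w$ and $h_v$ are independent.

Write $\chi_i=\omega_i\exp(p\ell_i)$, where $\omega_i^{p-1}=1$ and $\ell=(\ell_i):G_{F,\Sigma}\to\Z_p^d$ is a homomorphism. For a decomposition group $G_v$ at $v|p$,
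\begin{equation}\label{ranktwo}
\text{$\ell(G_v)$ has rank at least two.}
\end{equation}
Indeed, a $\chi_i$ of weight $1$ has infinite order on inertia. A $\chi_i$ of weight $0$ has finite order on inertia, but infinite order on $G_v$, since $J$ has finite torsion over every finite extension of $\Q_p$.

For $a\in(\Z/(p-1))^d$ and $t\in\bD(\bar\Q_p)$, define the character
$$\eta_{a,t}(\sigma)=t^{\ell(\sigma)}\prod_i\omega_i(\sigma)^{a_i}.$$
Thus $\chi^\alpha=\eta_{a,\exp(p\alpha)}$ when $\alpha\equiv a\pmod{p-1}$. The same formula gives a character $\eta_a$ with values in $\cA^*$. As in (\ref{control}), the $\cA$-module
$$M_a=H^2(G_{F,\Sigma},\cA(\eta_a)(1))$$
is finitely generated, and its fiber at $t$ is $H^2(G_{F,\Sigma},\eta_{a,t}(1))$. These fibers therefore have bounded dimension. They are non-zero exactly at the zeros of the annihilator $I_a$ of $M_a$.

\begin{lem}\label{points}
The ideal $I_a$ does not vanish at $t$ in either of the following cases:

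(i) $t\in\mu$, and $t^{\ell}$ is non-trivial on $G_v$ for every $v|p$;

(ii) $w(a)=0$, and $t=\exp(p\alpha)$ for some $\alpha\in\Z^d$ with $w(\alpha)=0$ and $h_v(\alpha)\neq0$ for every $v|p$.
\end{lem}
{\em Proof.} In both cases, $\eta=\eta_{a,t}$ is non-trivial on each $G_v$, so $H^2(G_v,\eta(1))=0$. By Poitou--Tate duality, $H^2(G_{F,\Sigma},\eta(1))$ is dual to the space of classes in $H^1(G_{F,\Sigma},\eta^{-1})$ that are trivial at all $v|p$. In case (i), $\eta$ has finite order, and this space vanishes by the finiteness of class numbers. In case (ii), $\eta$ is algebraic and $\eta\eta^c=1$. The space lies in $H^1_f(F,\eta^{-1})$, which vanishes by lemma \ref{anti}. $\Box$

\begin{lem}\label{special}
Suppose that $w(a)=0$. Then $I_a\neq0$, and no special hyperplane for $I_a$ contains a point $\alpha\in\Z^d$ with $w(\alpha)=0$.
\end{lem}
{\em Proof.} The first assertion follows from lemma \ref{points}(ii). Let $H$ be a special hyperplane $\langle m,x\rangle=k$, and suppose that
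$$H_0=\{\alpha\in H\cap\Z^d:w(\alpha)=0\}$$
is non-empty. It is a coset of a lattice of rank at least $d-2$. By lemma \ref{points}(ii), $\prod_vh_v$ vanishes on $H_0$. Since $H_0$ is Zariski dense in its affine span, a single $h_v$ vanishes on it. Comparing dimensions, we see that this span is the linear space $\{w=h_v=0\}$. In particular $0\in H$, so $k=0$, and $I_a$ vanishes at every $t\in\mu$ with $t^m=1$.

These points $t$ are the characters of finite order of $\Z_p^d/\Z_pm\simeq\Z_p^{d-1}$. By (\ref{ranktwo}), each $\ell(G_v)$ has non-zero image in this quotient. Choose a linear form $\Z_p^{d-1}\to\Z_p$ that is non-zero on each of these images, and compose it with a character of $\Z_p$ of large finite order. The resulting $t$ contradicts lemma \ref{points}(i). $\Box$

\section{Preliminaries on dimensions}

We return to an arbitrary curve, and write $S_n=\Sym^nV$.

\begin{lem}\label{graded}
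For $n\geq2$, the representation $Z_n$ is a quotient of $\wedge^2V\otimes S_{n-2}$. In the Grothendieck group,
$$[Z_n]=[V\otimes S_{n-1}]-[S_n]-[S_{n-2}(1)].$$
\end{lem}
{\em Proof.} The degree $n$ part of the free metabelian Lie algebra on $V$ is the image of the Koszul map $\wedge^2V\otimes S_{n-2}\to V\otimes S_{n-1}$. This is also the kernel of multiplication $V\otimes S_{n-1}\to S_n$. Since surface groups are $1$-formal, $\oplus Z_n$ is the quotient of this Lie algebra by the ideal generated by the line $\Q_p(1)\subset\wedge^2V$ dual to the cup product \cite{PS}. That ideal is a non-zero cyclic submodule of the torsion-free $\Sym V$-module $V\otimes\Sym V$. So its part of degree $n$ is $S_{n-2}(1)$. $\Box$

\begin{cor}\label{count}
We have
$$\dim Z_n=\frac{2g-2}{(2g-1)!}\,n^{2g-1}+O(n^{2g-2}).$$
If $K=\Q$, the minus part for complex conjugation and the Hodge filtration satisfy
$$\dim Z_n^-=\tfrac12\dim Z_n+O(n^{g-1}),\qquad\dim F^0D_{dR}(Z_n)=O(n^{g-1}).$$
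\end{cor}
{\em Proof.} The first formula follows from the lemma. The traces of $c$ on the $S_n$ have generating function $(1-t^2)^{-g}$, so the trace on $Z_n$ is $O(n^{g-1})$. Finally, $F^1D_{dR}(V)=0$, and $V_0=F^0D_{dR}(V)$ has dimension $g$. Hence $F^0D_{dR}(Z_n)$ is a quotient of $\wedge^2V_0\otimes\Sym^{n-2}V_0$. $\Box$

\section{Proofs}

{\em Proof of theorem \ref{main}.} We may assume $n\geq3$. The functor $H^2(G_T,\cdot)$ is right exact on $\Q_p$-representations. By lemma \ref{graded}, it therefore suffices to bound $H^2(G_T,\wedge^2V\otimes\Sym^{n-2}V)$. The Weil pairing shows that the kernel of the action on $V$ acts trivially on $\Q_p(1)$. So proposition \ref{galois} applies, with $V'=\wedge^2V$ and $d=2g$. $\Box$
\medskip

{\em Proof of corollary \ref{dims}.} The dimension of $W_n^{DR}/F^0$ is the sum over $i\leq n$ of $\dim Z_i-\dim F^0D_{dR}(Z_i)$. So the second formula follows from corollary \ref{count}, as does
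$$\sum_{i\leq n}\dim Z_i^-=\frac{g-1}{(2g)!}\,n^{2g}+O(n^{2g-1}).$$

Let $G$ be $G_T$ or the decomposition group $G_p$, and write $h^j$ for $\dim H^j$. The weights of crystalline Frobenius show that $H^0(G,Z_i)=0$ for all $i$, and that $H^2(G_p,Z_i)=0$ for $i\neq2$. By \cite{kim1}, section 1, $H^1(G,W_n)$ is the product of $H^1(G,Z_n)$ with the zero locus of an algebraic map $H^1(G,W_{n-1})\to H^2(G,Z_n)$. By induction, it is cut out by $\sum_{i\leq n}h^2(G,Z_i)$ equations in an affine space of dimension $\sum_{i\leq n}h^1(G,Z_i)$. The Euler characteristic formulas read
$$h^1(G_T,Z_i)=\dim Z_i^-+h^2(G_T,Z_i),\qquad h^1(G_p,Z_i)=\dim Z_i+h^2(G_p,Z_i).$$
With theorem \ref{main}, the first of them gives
$$\dim H^1_f(G_T,W_n)\leq\sum_{i\leq n}\dim Z_i^-+O(n^{2g-1}).$$

For the lower bound, recall that $H^1_f(G_p,W_n)\simeq W_n^{DR}/F^0$ is smooth (\cite{kim3}, section 1). Near the trivial class, it is therefore cut out of its ambient affine space by
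$$\sum_{i\leq n}h^1(G_p,Z_i)-\dim W_n^{DR}/F^0=O(n^g)$$
equations. Their pull-backs define $H^1_f(G_T,W_n)$ inside $H^1(G_T,W_n)$ near the trivial class. By Krull's theorem,
\begin{align*}
\dim H^1_f(G_T,W_n)&\geq\sum_{i\leq n}\bigl(h^1(G_T,Z_i)-h^2(G_T,Z_i)\bigr)-O(n^g)\\
&=\sum_{i\leq n}\dim Z_i^--O(n^g).\quad\Box
\end{align*}

{\em Proof of corollary \ref{finite}.} This is Kim's argument. For large $n$, corollary \ref{dims} provides a non-zero regular function on $W_n^{DR}/F^0$ that vanishes on the image of the Selmer variety. By \cite{kim2}, theorem 1, each residue disc of $X(\Q_p)$ has Zariski dense image in $(U/U^{n+1})^{DR}/F^0$, and hence in $W_n^{DR}/F^0$. So on each of the finitely many residue discs, our function pulls back to a non-zero convergent power series. Such a series has finitely many zeros in $p\Z_p$. $\Box$
\medskip

{\bf Remark:} Impose on $\mathrm{Lie}\,U$ any set of Lie identities, which in characteristic zero may be taken multilinear. If they all hold in metabelian Lie algebras, the quotient surjects onto $\mathrm{Lie}\,W$, and corollary \ref{finite} holds for it too. Suppose instead that one of them, of degree $n\geq2$, does not. The multilinear part of degree $n$ of the free metabelian Lie algebra is an irreducible representation of the symmetric group. So the identities imply $(\ad x)^{n-1}y=0$ modulo the second derived algebra of the free Lie algebra on $x,y$. That subalgebra has no terms linear in $y$, so this Engel identity holds exactly. By Kostrikin's theorem \cite{kostrikin}, the quotient is then finite-dimensional.
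\medskip

{\em Proof of theorem \ref{cm}.} Take $F$ as in section 3. Enlarging $T$ can only increase $H^1$, and hence $H^2$, by the Euler characteristic formula. We may thus assume that $F$ is unramified outside $T$, and restrict to $G_{F,T}$.

Since $\chi_1\chi_2=\kappa$, the representation $\wedge^2V\otimes\Sym^{i-2}V$ is a sum of characters $\chi^\alpha(1)$ with $w(\alpha)=i-2$ and $\|\alpha\|\leq i$, in which each index $\alpha\in\Z^{2g}$ is used at most $\binom{2g}{2}$ times. Let $i\geq3$. For $v\nmid p$, Frobenius at $v$ acts on $\chi^\alpha$ with non-zero weight, so every class in $H^1(G_v,\chi^\alpha(1))$ is unramified. Thus $G_{F,T}$ and $G_{F,\Sigma}$ have the same $H^1$ with these coefficients. By the Euler characteristic formula, their $H^2$ have the same dimension.

The fibers of the modules $M_a$ have bounded dimension. By lemma \ref{graded}, it therefore suffices to find $e$ such that
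$$\#\{\alpha\in\Z^{2g}:\ \|\alpha\|\leq n,\ \ e\,|\,w(\alpha),\ \ H^2(G_{F,\Sigma},\chi^\alpha(1))\neq0\}=O(n^{2g-2+\epsilon}).$$

Apply proposition \ref{zeros} to the ideals $I_a$ with $w(a)=0$, and let $H$ be one of the finitely many special hyperplanes obtained. The set $w(H\cap\Z^{2g})$ is a coset of a subgroup of $\Z$. By lemma \ref{special}, it does not contain zero. So there is an integer $e_H\geq1$ that divides none of its elements. Let $e$ be a common multiple of $p-1$ and all the $e_H$.

If $\alpha$ belongs to the set being counted, its class $a$ modulo $p-1$ satisfies $w(a)=0$, and $I_a$ vanishes at $\exp(p\alpha)$. By the choice of $e$, the point $\alpha$ lies on none of the hyperplanes $H$. Proposition \ref{zeros} now gives the required bound. $\Box$
\medskip

{\bf Remark:} By lemma \ref{points}(i), all the ideals $I_a$ are non-zero. So the congruence condition in theorem \ref{cm} could be dropped if none of them had a special hyperplane. We have not been able to exclude such hyperplanes when $w(a)\neq0$, or when they contain no integer point of weight zero.

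\begin{thebibliography}{99}

\bibitem{AW} K. Ardakov and S. Wadsley, Verma modules for Iwasawa algebras are faithful. M\"unster J. Math. 7 (2014).

\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals. Duke Math. J. 59 (1989).

\bibitem{CCL} R. Cluckers, G. Comte and F. Loeser, Non-Archimedean Yomdin--Gromov parametrizations and points of bounded height. Forum Math. Pi 3 (2015).

\bibitem{CK} J. Coates and M. Kim, Selmer varieties for curves with CM Jacobians. Kyoto J. Math. 50 (2010); arXiv:0810.3354.

\bibitem{dogra} N. Dogra, Unlikely intersections and the Chabauty--Kim method over number fields. arXiv:1903.05032.

\bibitem{EH} J. S. Ellenberg and D. R. Hast, Rational points on solvable curves over $\Q$ via non-abelian Chabauty. arXiv:1706.00525.

\bibitem{fu} W. Fu, Sharp bounds for multiplicities of Bianchi modular forms. arXiv:2201.11190.

\bibitem{jannsen} U. Jannsen, On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology. In: Galois groups over $\Q$, Springer, 1989.

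\bibitem{dejong} A. J. de Jong, \'Etale fundamental groups of non-Archimedean analytic spaces. Compositio Math. 97 (1995).

\bibitem{kim1} M. Kim, The motivic fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ and the theorem of Siegel. Invent. Math. 161 (2005).

\bibitem{kim2} M. Kim, The unipotent Albanese map and Selmer varieties for curves. Publ. Res. Inst. Math. Sci. 45 (2009).

\bibitem{kim3} M. Kim, Tangential localization for Selmer varieties. Duke Math. J. 161 (2012).

\bibitem{kostrikin} A. I. Kostrikin, Around Burnside. Springer, 1990.

\bibitem{lazard} M. Lazard, Groupes analytiques $p$-adiques. Publ. Math. IH\'ES 26 (1965).

\bibitem{martin} A. Martin, Lie weights for CM curves and unipotent Selmer dimensions. arXiv:2610.12013.

\bibitem{monsky} P. Monsky, On $p$-adic power series. Math. Ann. 255 (1981).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, Cohomology of number fields. Second edition, Springer, 2008.

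\bibitem{NT} J. Newton and J. A. Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type. J. Eur. Math. Soc. 25 (2023).

\bibitem{PS} S. Papadima and A. I. Suciu, Chen Lie algebras. Int. Math. Res. Not. 2004, no. 21.

\bibitem{serban} V. Serban, An infinitesimal $p$-adic multiplicative Manin--Mumford conjecture. arXiv:1607.01428.

\bibitem{shimura} G. Shimura, Abelian varieties with complex multiplication and modular functions. Princeton University Press, 1998.

\bibitem{thorne} J. A. Thorne, On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations. Pure Appl. Math. Q. 18 (2022); arXiv:2207.04925.

\bibitem{zehavi} S. Zehavi, The Chabauty--Kim dimension inequality via noncommutative Iwasawa theory. arXiv:2611.18218.

\end{thebibliography}

\end{document}
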